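\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\L{{\mathcal L}}
\def\S{{\mathcal S}}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Necessity of Levinson's condition]
{Levinson's condition is necessary for invariant subspaces of
operators with real spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An operator whose spectrum is real and has more than one point has
invariant subspaces as soon as its resolvent obeys Levinson's
$\log\log$ condition. We prove the converse on Hilbert space: for
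every monotone majorant that violates the condition, there is an
operator with spectrum $[-1,1]$ which obeys the majorant and has no
non-trivial closed invariant subspace. The construction works for
commuting tuples, and it also gives the converse of Wermer's theorem
for all monotone weights tending to infinity.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A functional calculus that contains test functions of small support
cuts an operator into pieces. If $P$ is a bounded operator with real
spectrum, then the closed range of $f(P)$ is invariant under $P$, and
it is a non-trivial subspace when $f$ equals $1$ near one point of the
spectrum and $0$ near another. Such a calculus is provided by the
Cauchy--Green formula
\begin{equation}\label{CG}
f(P)=-\frac1\pi\int\partial_{\bar z}\tilde f(z)\,(z-P)^{-1}L(dz),
\end{equation}
where $\tilde f$ is an almost holomorphic extension of $f$ and $L(dz)$
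is Lebesgue measure. The formula is due to Dynkin \cite{Dy}, and it
became a standard tool after the work of Helffer and Sj\"ostrand
\cite{HS}. For resolvents of temperate growth it applies to all
$f\in C_0^\infty(\R)$, and Andersson and Sj\"ostrand \cite{AS}
iterated it to obtain a calculus for tuples of such operators,
commuting or not.

Much faster growth can be tolerated. Let us write the bound on the
resolvent as
\begin{equation}\label{res}
\|(z-P)^{-1}\|\le\frac{M(|\Im z|)}{|\Im z|},\qquad z\in\C\setminus\R,
\end{equation}
with $M$ non-increasing, so that $M=1$ for a self-adjoint operator.
The larger $M$ is, the flatter $\partial_{\bar z}\tilde f$ has to be,
but test functions of small support remain available under Levinson's
condition \cite{Le},
\begin{equation}\label{lev}
\int_0^1\log^+\log M(y)\,dy<\infty .
\end{equation}
Lyubich and Matsaev \cite{LM} proved in 1962 that \eqref{res} and
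\eqref{lev} yield spectral subspaces for $P$. The counterpart for the
unit circle is Wermer's theorem of 1952: an invertible operator $T$
with more than one point in its spectrum and with
\begin{equation}\label{wer}
\sum_{k\in\Z}\frac{\log^+\|T^k\|}{1+k^2}<\infty
\end{equation}
has a non-trivial closed subspace invariant under every operator
commuting with $T$. (See \cite{We}, and \cite{Do1}, \cite[Chapter
5]{CF} for this form of the statement.)

When \eqref{lev} or \eqref{wer} fails, the test functions become
quasi-analytic and the calculus no longer localizes. This does not by
itself rule out invariant subspaces; for regular bilateral weighted
shifts, for instance, Domar \cite{Do2} found them by other means. So
it remained to decide whether \eqref{lev} and \eqref{wer} are only the
limits of a method, or the true limits for the existence of invariant
subspaces. On Hilbert space the second alternative implies a negative
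solution of the invariant subspace problem, and that problem was
settled only very recently.

Call an operator \emph{transitive} if it has no closed invariant
subspace other than $0$ and the whole space. Transitive operators on
Banach spaces were found by Enflo \cite{En} and Read \cite{Re}. The
first one on Hilbert space was constructed in \cite{Cl}, following the
negative solution of the hyperinvariant subspace problem in \cite{OA};
see Tao \cite{Tao} for an exposition. Badea has since given
quasinilpotent examples \cite{Ba1}, and examples with slowly growing
positive powers whose spectrum is the closed disc \cite{Ba2}. There
are also examples whose spectrum is an arc (Lizama \cite{Li}) or an
annulus (Badea and O'Loughlin \cite{BO}). As far as we know, none of
these works reaches the thresholds \eqref{lev} and \eqref{wer} for a
spectrum larger than a point.

In this paper we show that both thresholds are exact on Hilbert space.
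\emph{For every non-increasing $M$ with $\inf M>1$ that violates
\eqref{lev}, there is a transitive operator $P$ on $\ell^2$ with
spectrum $[-1,1]$ which satisfies \eqref{res}} (Theorem~\ref{real}).
No regularity of $M$ is needed. \emph{Likewise, for every subadditive
$\omega\ge0$ on $\Z$ which increases to infinity in both directions
and has $\sum\omega(k)/(1+k^2)=\infty$, there is a transitive operator
$T$ on $\ell^2$, whose spectrum is the unit circle, with}
\begin{equation}\label{pow}
\|T^k\|\le e^{\omega(k)},\qquad k\in\Z
\end{equation}
(Theorem~\ref{circle}). We prove both results for commuting tuples,
with a separate majorant for each member.

The proof is self-contained, so it also gives a new and short
construction of a transitive operator. From \cite{Cl} we borrow the
general scheme: the operator is a limit of matrices, each space is
embedded diagonally in two copies of itself, and the copies are
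treated independently, so that estimates survive by averaging. The
matrices in \cite{Cl} are nilpotent, and the copies are joined by an
algebraic identity. Here every matrix is similar to a unitary one, and
the copies are joined by Beurling's uniqueness theorem for
quasi-analytic functions. Thus the phenomenon that destroys the
calculus \eqref{CG} is used to destroy the invariant subspaces as
well. The imaginary part of our operator $P$ can be made arbitrarily
small, but we have not been able to make it compact; see
Remark~\ref{compact}.

The paper is arranged as follows.

Section~\ref{qa} recalls Beurling's theorem and derives a version for
functions on a finite grid.

Section~\ref{models} contains the main step, in which two
finite-dimensional tuples are joined into one.

In Section~\ref{iter} we iterate this step and obtain \eqref{pow}.

In Section~\ref{realsp} we pass to real spectra and prove that
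\eqref{lev} is necessary and sufficient.

Section~\ref{further} gives some examples.

\section{Quasi-analytic functions on a grid}\label{qa}

\begin{df}
A function $\omega\colon\Z\to[0,\infty[$ is a \emph{quasi-analytic
weight} if $\omega(0)=0$, $\omega(k+l)\le\omega(k)+\omega(l)$, the
sequences $\omega(k)$ and $\omega(-k)$, $k\ge0$, are non-decreasing
and tend to infinity, and $\sum_{k\ne0}\omega(k)/k^2=\infty$.
\end{df}

Until the end of Section~\ref{iter} we fix quasi-analytic weights
$\omega_1,\dots,\omega_m$ and put
$$
\omega(k)=\omega_1(k_1)+\dots+\omega_m(k_m),\qquad k\in\Z^m .
$$
Then $\omega$ is subadditive, $\omega(k)>0$ for $k\neq0$, and the sets
$\{\omega\le C\}$ are finite. Whatever we prove for $\omega$ applies
also to $\omega(-k)$, and to $\eta\omega$ for $\eta>0$. The torus
$\T^m$ carries normalized Haar measure. The first lemma is due to
Beurling \cite{Be}, cf.\ \cite[Chapter VII]{Ko}; we include a proof.

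\begin{lma}\label{beurling}
Let $f\in L^2(\T^m)$ and $\sum|\hat f(k)|^2e^{2\omega(k)}<\infty$. If
$f$ vanishes on a set of positive measure, then $f=0$.
\end{lma}

\begin{proof}
Let $E$ be the zero set, and suppose first that $m=1$. After scaling,
reflection and rotation we may assume that the sum is at most $1$,
that $\sum_{n\ge1}\omega(-n)/n^2=\infty$, and that $1$ is a density
point of $E$. Let $p_r\le2/(1-r)$ be the Poisson kernel at the point
$r\in[0,1[$. The function $r\mapsto\int_Ep_r$ is continuous and
positive and tends to $1$ as $r\to1$, so it is bounded below by some
$\alpha\in\,]0,1]$.

Put $\rho_n=e^{-\omega(-n)}$ and $f_n=\sum_{k\ge-n}\hat f(k)z^k$, so
that $\|f-f_n\|\le\rho_n$. Then $F_n=z^nf_n$ is in the Hardy space
$H^2$, and $\int|F_n|^2u\le2$, where $u=1+\rho_n^{-2}1_E$. By
subharmonicity and Jensen's inequality,
$$
\log|F_n(r)|^2\le\int p_r\log(|F_n|^2u)-\int p_r\log u
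\le\log\frac4{1-r}+2\alpha\log\rho_n ,
$$
that is, $|F_n(r)|\le2(1-r)^{-1/2}\rho_n^\alpha$. For real $s\ge n+1$,
termwise integration gives
$$
\int_0^{2\pi}f_n(e^{i\theta})e^{is\theta}d\theta
=\frac{e^{2\pi is}-1}{i}\int_0^1F_n(r)r^{s-n-1}dr .
$$
Hence $G(s)=\int_0^{2\pi}f(e^{i\theta})e^{is\theta}d\theta$ satisfies
$|G(s)|\le8\rho_n^\alpha+2\pi\rho_n\le15\rho_n^\alpha$ for $s\ge n+1$,
and so $\int_1^\infty s^{-2}\log|G(s)|\,ds=-\infty$. Since $G$ is
entire and bounded in the upper half-plane, $G=0$, and therefore
$f=0$.

For general $m$, Fubini's theorem shows that almost every restriction
of $f$ to a circle in the $j$:th coordinate direction satisfies the
summability hypothesis for $\omega_j$. Thus almost every such circle
meets $E$ in a set of zero or full measure. It follows that $E$ is
invariant, up to null sets, under rotation of each variable, so $E$
has full measure.
\end{proof}

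Let $\Lambda_n=\{z\in\T^m;\ z_1^n=\dots=z_m^n=1\}$, with normalized
counting measure, and let $L_n=L^2(\Lambda_n)$. The monomials $z^k$,
$k\in\Z^m/n\Z^m$, form an orthonormal basis in $L_n$. We put
$$
\omega^{[n]}(k)=\min\{\omega(l);\ l\equiv k\bmod n\Z^m\}.
$$

\begin{lma}\label{grid}
Let $C\ge1$. If $n$ is large enough, then every $f\in L_n$ with
$$
\|f\|\ge1/C,\qquad\sum_{k\in\Z^m/n\Z^m}|\hat f(k)|^2e^{2\omega^{[n]}(k)}\le C^2
$$
is non-zero at more than half of the points of $\Lambda_n$.
\end{lma}

\begin{proof}
Suppose that $f_n$ are counterexamples for a sequence $n\to\infty$.
Choosing in each residue class a representative that minimizes
$\omega$, we extend $f_n$ to a trigonometric polynomial $g_n$ on
$\T^m$ with $\|g_n\|=\|f_n\|$ and
$\sum|\hat g_n(k)|^2e^{2\omega(k)}\le C^2$. Let $g_n^N$ be the part of
$g_n$ with frequencies in the finite set $\{\omega\le N\}$. Then
$\|g_n-g_n^N\|\le Ce^{-N}$, both in $L^2(\T^m)$ and in $L_n$. After
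passing to a subsequence, $g_n\to g$ in $L^2(\T^m)$, where $g\ne0$ and
$\sum|\hat g(k)|^2e^{2\omega(k)}\le C^2$. Moreover, $g_n^N\to g^N$
uniformly for each $N$.

Put $\chi(x)=\max(1-|x|/\delta,0)$. Since $f_n$ vanishes on at least
half of $\Lambda_n$,
$$
\int_{\Lambda_n}\chi(g_n^N)\ge\frac12-\frac{Ce^{-N}}\delta .
$$
The left hand side tends to $\int_{\T^m}\chi(g^N)$ as $n\to\infty$.
Letting $N\to\infty$ and then $\delta\to0$, we find that $g$ vanishes
on a set of measure at least $1/2$. This contradicts
Lemma~\ref{beurling}.
\end{proof}

We also need a standard fact about interpolation.

\begin{lma}\label{interp}
Let $\Sigma$ be one of the sets $\T^m$, $\T$, $[-1,1]$. Given finitely
many distinct points $x\in\Sigma$ and numbers $c_x$ with $|c_x|<1$,
there is a holomorphic polynomial $p$ with $p(x)=c_x$ and
$\max_\Sigma|p|<1$.
\end{lma}

\begin{proof}
Let $h_x(z)=\prod_j(1+\bar x_jz_j)/2$ on the torus or the circle, and
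$h_x(z)=1-(z-x)^2/4$ on the interval. Then $h_x(x)=1$ and $|h_x|<1$
elsewhere on $\Sigma$. As $N\to\infty$, the matrix $(h_x(x')^N)$ tends
to the identity and $\max_\Sigma\sum_x|h_x|^N\to1$. So for large $N$
we can take $p=\sum c_{x,N}h_x^N$, where $c_{x,N}\to c_x$.
\end{proof}

\section{Finite-dimensional models}\label{models}

From now on $q$ denotes a trigonometric polynomial on $\T^m$, and
$\|q\|_\infty$ its maximum modulus. For a commuting tuple
$t=(t_1,\dots,t_m)$ of invertible operators we write
$t^k=t_1^{k_1}\cdots t_m^{k_m}$ and $q(t)=\sum\hat q(k)t^k$. Inner
products are linear in the first variable.

\begin{df}
A \emph{model} on a finite-dimensional Hilbert space $V$ is a tuple
$t=Y^{-1}sY$, where $s$ is a commuting tuple of unitary operators and
$Y$ is invertible, such that
\begin{equation}\label{adm}
\|t^k\|<e^{\omega(k)},\qquad k\ne0 .
\end{equation}
The set of its joint eigenvalues is denoted $\sigma(t)\subset\T^m$.
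The model is \emph{simple} if for each $j$ the function $\Re z_j$ is
injective on $\sigma(t)$.
\end{df}

Observe that $q(t)$ depends only on the values of $q$ on $\sigma(t)$,
and that $\sup_k\|t^k\|<\infty$.

Let $\F$ be a finite set of trigonometric polynomials and let
$\epsilon>0$. We say that a model $t'$ on $V\oplus W$ is an
\emph{$(\F,\epsilon)$-extension} of a model $t$ on $V$, if for each
$q\in\F$ there is an operator $B_q$ on $W$ such that
\begin{equation}\label{ext}
\|q(t')-q(t)\oplus B_q\|<\epsilon,\qquad\|B_q\|\le\|q\|_\infty .
\end{equation}

Let $Z$ be the unitary tuple of multiplications by $z_1,\dots,z_m$ on
$L_n$. The next result spreads the vectors of a given model over most
of the spectrum of $Z$.

\begin{prop}\label{spread}
Let $t$ be a model on $V$, and let $\F$ and $\epsilon$ be given. For
all large $n$ there are an isometric embedding $V\subset L_n$ and an
invertible operator $X$ on $L_n$ such that
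\begin{itemize}
\item[(a)] $X^{-1}ZX$ is a model and an $(\F,\epsilon)$-extension of
$t$;
\item[(b)] if $v\in L_n$, $\|v\|\le2$, and the orthogonal projection
of $v$ on $V$ has norm at least $1/5$, then the function $Xv$ is
non-zero at more than half of the points of $\Lambda_n$.
\end{itemize}
The same statement holds with $(X^*)^{-1}v$ instead of $Xv$ in {\rm(b)}.
\end{prop}

\begin{proof}
Write $t=Y^{-1}sY$ and $c=\max(1,\|Y\|,\|Y^{-1}\|)$. We add to $\F$
the finitely many monomials $z^k$ with $0<\omega(k)\le4\log c$, and
decrease $\epsilon$ so that for these $k$,
\begin{equation}\label{marg}
\max(\|t^k\|,1)+\epsilon<e^{\omega(k)} .
\end{equation}
Put $\delta=\epsilon/4c^2$.

We first embed $V$. Take an orthonormal basis of joint eigenvectors
$e_i$ of $s$, with eigenvalues $\lambda^{(i)}\in\T^m$, and disjoint
cubes $Q_i\subset\Z^m$ with $N^m$ points each. We identify $e_i$ with
$$
b_i=N^{-m/2}\sum_{k\in Q_i}(\lambda^{(i)})^{-k}z^k .
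$$
When $n$ is large, the $b_i$ are orthonormal in $L_n$, and for a given
$l$,
$$
\|z^lb_i-(\lambda^{(i)})^lb_i\|^2=N^{-m}\,\#\big(Q_i\,\triangle\,(Q_i+l)\big),
$$
which tends to $0$ as $N\to\infty$. We can therefore fix $N$ and the
cubes so that, for all large $n$,
$$
\|q(Z)v-q(s)v\|\le\delta\|v\|,\qquad v\in V,
$$
whenever $q$ or $\bar q$ belongs to $\F$. Let $W=L_n\ominus V$, and
let $B_q$ be the compression of $q(Z)$ to $W$. Then
$\|B_q\|\le\|q\|_\infty$, and since $q(Z)^*=\bar q(Z)$,
\begin{equation}\label{near}
\|q(Z)-q(s)\oplus B_q\|\le2\delta,\qquad q\in\F .
\end{equation}

Next we introduce the weight. Let $A$ be the maximum of $\omega$ on
$\bigcup Q_i$. For $0<\eta\le1/2$, define the positive operator $D$ on
$L_n$ by
$$
Dz^k=e^{-\psi(k)}z^k,\qquad\psi(k)=\eta\max(\omega^{[n]}(k)-A,0).
$$
It is the identity on $V$. We have
$D^{-1}Z^lDz^k=e^{\psi(k+l)-\psi(k)}z^{k+l}$, and by subadditivity,
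$-\eta\omega(-l)\le\psi(k+l)-\psi(k)\le\eta\omega(l)$. Hence
\begin{equation}\label{shift}
\|D^{-1}Z^lD\|\le e^{\eta\omega(l)},\qquad
\|D^{-1}Z^lD-Z^l\|\le e^{\eta(\omega(l)+\omega(-l))}-1 .
\end{equation}
We fix $\eta$, independently of $n$, so small that
$\|D^{-1}q(Z)D-q(Z)\|\le\delta$ for $q\in\F$. Put
$$
X=D\,(Y\oplus I_W),\qquad t'=X^{-1}ZX .
$$
In view of \eqref{near}, $\|q(t')-q(t)\oplus B_q\|\le3c^2\delta<\epsilon$
for $q\in\F$. Together with \eqref{marg} this gives \eqref{adm} for
$t'$ when $0<\omega(k)\le4\log c$. For the other $k\neq0$,
\eqref{shift} gives
$\|(t')^k\|\le c^2e^{\omega(k)/2}<e^{\omega(k)}$. This proves (a).

Let $v$ be as in (b) and $f=Xv$. The component of $f$ in $V$ is
obtained by applying $Y$ to that of $v$, so $\|f\|\ge1/5c$. Since
$\eta\omega^{[n]}\le\psi+\eta A$, we also have
$$
\sum|\hat f(k)|^2e^{2\eta\omega^{[n]}(k)}\le4c^2e^{2\eta A}.
$$
These bounds do not depend on $n$, so (b) follows from
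Lemma~\ref{grid}, applied to $\eta\omega$.

For the last statement, put $t^\sharp=((t_1^*)^{-1},\dots,(t_m^*)^{-1})$.
This is a model for the weight $\omega(-k)$, and
$q(t)^*=\bar q(t^\sharp)$. Apply what we have proved to $t^\sharp$ and
to the conjugates of the elements of $\F$. If $X_1$ is the resulting
operator, then $X=(X_1^*)^{-1}$ has the required properties, because
$(X^{-1}ZX)^\sharp=X_1^{-1}ZX_1$.
\end{proof}

Two functions that are each non-zero on more than half of $\Lambda_n$
have a non-zero product. This allows us to join two models. Below,
$v_-$, $v_+$, $v_0$ denote the components of a vector
$v\in V_-\oplus V_+\oplus W$.

\begin{prop}\label{join}
Let $t_\pm$ be models on $V_\pm$, and let $\F$ and $\epsilon$ be
given. There are a simple model $t'$ on a space
$V_-\oplus V_+\oplus W$ and a number $\kappa>1$ such that
\begin{itemize}
\item[(a)] $t'$ is an $(\F,\epsilon)$-extension of $t_-\oplus t_+$;
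\item[(b)] $\sigma(t')$ is $\epsilon$-dense in $\T^m$;
\item[(c)] if $\|v\|,\|w\|\le2$ and $\|v_-\|,\|w_+\|\ge1/5$, then
there is $q$ with
$$
\|q\|_\infty<1,\qquad\|q(t')\|<\kappa,\qquad\Re\langle q(t')v,w\rangle>1 .
$$
\end{itemize}
\end{prop}

\begin{proof}
Apply the first version of Proposition~\ref{spread} to $t_-$ and the
second version to $t_+$, with the same $n$, taken so large that
$\Lambda_n$ is $\epsilon/2$-dense. We get operators $X_\pm$, and we
regard $V_-$ and $V_+$ as subspaces of the first and the second
summand of $L_n\oplus L_n$. The tuple
$$
t^\circ=X_-^{-1}ZX_-\oplus X_+^{-1}ZX_+
$$
is a model and an $(\F,\epsilon)$-extension of $t_-\oplus t_+$.

If $v=(v^1,v^2)$ and $w=(w^1,w^2)$ in $L_n\oplus L_n$ are as in (c),
then
$$
I(v,w)=\int_{\Lambda_n}|X_-v^1|\,|(X_+^*)^{-1}w^2|>0 .
$$
Such pairs form a compact set, so $I$ has a positive lower bound on
it. For $R\ge1$ put
$$
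\Xi=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\begin{pmatrix}RX_-&0\\0&R^{-1}X_+\end{pmatrix}.
$$
The first factor is unitary and commutes with $Z\oplus Z$, so
$t^\circ=\Xi^{-1}(Z\oplus Z)\Xi$ for every $R$. Identify
$L_n\oplus L_n$ with $L^2(\Omega)$, where $\Omega$ consists of two
copies of $\Lambda_n$. On these copies,
\begin{align*}
\sqrt2\,\Xi v&=RX_-v^1\pm R^{-1}X_+v^2,\\
\sqrt2\,(\Xi^*)^{-1}w&=R^{-1}(X_-^*)^{-1}w^1\pm R(X_+^*)^{-1}w^2 .
\end{align*}
Thus $\int_\Omega|\Xi v|\,|(\Xi^*)^{-1}w|=R^2I(v,w)+O(1)$ as
$R\to\infty$, uniformly on bounded sets. We fix $R$ so that
\begin{equation}\label{mass}
\int_\Omega|\Xi v|\,|(\Xi^*)^{-1}w|>2
\end{equation}
for all $v,w$ as in (c), and put $\kappa=1+\|\Xi\|\,\|\Xi^{-1}\|$.

It remains to split the double eigenvalues of $t^\circ$. Choose a map
$\lambda\colon\Omega\to\T^m$, close to the natural projection
$\Omega\to\Lambda_n$, such that each $\Re\lambda_j$ is injective. Let
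$Z'$ be the tuple of multiplications by $\lambda_1,\dots,\lambda_m$,
and put $t'=\Xi^{-1}Z'\Xi$. Whatever $\lambda$ is, we have
\begin{equation}\label{kappa}
\|q(t')\|\le(\kappa-1)\|q\|_\infty .
\end{equation}
So \eqref{adm} holds for $t'$, except possibly for the finitely many
$k$ with $e^{\omega(k)}\le\kappa$. For these $k$, the strict
inequalities \eqref{adm} are inherited from $t^\circ$ when $\lambda$
is close enough to the projection, and so are the finitely many strict
inequalities \eqref{ext}. Hence $t'$ is a simple model, and (a) and
(b) hold.

Finally,
$$
\langle q(t')v,w\rangle=\int_\Omega(q\circ\lambda)\,\Xi v\;\overline{(\Xi^*)^{-1}w}.
$$
Since $\lambda$ is injective, Lemma~\ref{interp} gives $q$ with
$\|q\|_\infty<1$ such that $|q\circ\lambda|=1/2$ and the integrand is
non-negative. Now (c) follows from \eqref{mass} and \eqref{kappa}.
\end{proof}

\section{Construction by iteration}\label{iter}

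Property (c) above must be kept, with the same $\kappa$, through all
later steps. We put it in a form that is stable under direct sums; it
plays the role of the averaging argument in \cite{Cl}.

\begin{df}
Let $t$ be a model on $K$, let $\S$ be a compact set of pairs of unit
vectors in $K$, and let $\kappa>1$. We say that $t$ \emph{links $\S$
with constant $\kappa$}, if for all $(a,b)\in\S$ and all $v,w\in K$
there is $q$ such that $\|q\|_\infty<1$, $\|q(t)\|<\kappa$, and
\begin{equation}\label{link}
\Re\langle q(t)v,w\rangle+\|v-a\|^2+\|w-b\|^2>\frac14 .
\end{equation}
\end{df}

When $\|v-a\|>1/2$ or $\|w-b\|>1/2$, one can take $q=0$. The set where
$\|v-a\|\le1$ and $\|w-b\|\le1$ is compact, and outside it $q=0$ makes
the left hand side of \eqref{link} larger than $1$. It follows that
$q$ can always be chosen from a fixed \emph{finite} set $\L$, and in
such a way that the left hand side of \eqref{link} is at least
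$1/4+\delta$, for a fixed $\delta>0$. We call $\L$ a \emph{linking
set} and $\delta$ its \emph{margin}.

\begin{prop}\label{step}
Let $t$ be a model on $K$ that links $\S_1,\dots,\S_r$ with constants
$\kappa_1,\dots,\kappa_r$, where $r\ge0$. Let $\F$ and $\epsilon$ be
given. Then there is a simple model $t'$ on a Hilbert space
$K'\supset K$, with $\dim K'\ge2\dim K$, such that
\begin{itemize}
\item[(a)] for $q\in\F$ and $v\in K$,
$$
\|q(t')v-q(t)v\|\le\epsilon\|v\|,\qquad
\|q(t')\|\le\max(\|q(t)\|,\|q\|_\infty)+\epsilon;
$$
\item[(b)] $\sigma(t')$ is $\epsilon$-dense in $\T^m$;
\item[(c)] $t'$ links $\S_1,\dots,\S_r$ with the same constants
$\kappa_1,\dots,\kappa_r$;
\item[(d)] $t'$ links the set of all pairs of unit vectors in $K$,
with some constant.
\end{itemize}
\end{prop}

\begin{proof}
Let $\L_i$ be a linking set for $\S_i$, and let $\delta$ be a common
margin. Choose $\gamma\in\T$ close to $1$, such that $\sigma(t)$ and
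$\sigma(\gamma t)$ are disjoint and
$\|q(\gamma t)-q(t)\|\le\epsilon/2$ for $q\in\F$. The tuple
$\gamma t=(\gamma t_1,\dots,\gamma t_m)$ is again a model. For each
$i$ and each pair $q_-,q_+\in\L_i$, Lemma~\ref{interp} provides $q$
with
\begin{equation}\label{merge}
\|q\|_\infty<1,\qquad q(t)=q_-(t),\qquad q(\gamma t)=q_+(t).
\end{equation}
Let $\F'$ consist of these finitely many $q$ together with $\F$. Take
$\epsilon'>0$ such that $\epsilon'\le\epsilon/2$, $4\epsilon'<\delta$,
and
\begin{equation}\label{room}
\max(\|q(t)\|,1)+\epsilon'<\kappa_i,\qquad q\in\L_i,\quad1\le i\le r .
\end{equation}
Apply Proposition~\ref{join} to $t_-=t$, $t_+=\gamma t$, $\F'$ and
$\epsilon'$. We get $t'$ on $K'=K\oplus K\oplus W$, and we embed $K$
isometrically in $K'$ by
$$
a\mapsto(a,a,0)/\sqrt2 .
$$
For $q\in\F$, the operator $q(t')$ is within $\epsilon$ of
$q(t)\oplus q(t)\oplus B_q$. This gives (a), and (b) is clear.

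Let $a,b$ be unit vectors in $K$. To verify \eqref{link} for $t'$, we
need only consider $v,w\in K'$ with $\|v-a\|,\|w-b\|\le1/2$. Then
$\|v\|,\|w\|\le2$, and $\|v_-\|,\|w_+\|\ge1/\sqrt2-1/2>1/5$. So (d)
follows from Proposition~\ref{join}\,(c).

Now suppose that $(a,b)\in\S_i$. For each sign, apply the linking
property of $t$ to the vectors $\sqrt2v_\pm,\sqrt2w_\pm\in K$ and
divide by $2$. We get $q_\pm\in\L_i$ with
$$
\Re\langle q_\pm(t)v_\pm,w_\pm\rangle
+\Big\|v_\pm-\frac a{\sqrt2}\Big\|^2+\Big\|w_\pm-\frac b{\sqrt2}\Big\|^2
\ge\frac18+\frac\delta2 .
$$
Let $q\in\F'$ be as in \eqref{merge}. Then $q(t')$ is within
$\epsilon'$ of $q_-(t)\oplus q_+(t)\oplus B_q$, where $\|B_q\|\le1$,
so $\|q(t')\|<\kappa_i$ by \eqref{room}. Moreover,
$$
\Re\langle B_qv_0,w_0\rangle+\|v_0\|^2+\|w_0\|^2\ge0 .
$$
Adding the three inequalities, we obtain in $K'$,
$$
\Re\langle q(t')v,w\rangle+\|v-a\|^2+\|w-b\|^2
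\ge\frac14+\delta-4\epsilon'>\frac14 .
$$
This proves (c).
\end{proof}

\begin{thm}\label{circle}
Let $\omega_1,\dots,\omega_m$ be quasi-analytic weights. There is a
commuting tuple $T=(T_1,\dots,T_m)$ of invertible operators on a
separable infinite-dimensional complex Hilbert space such that
\begin{itemize}
\item[(a)] $\|T^k\|\le e^{\omega_1(k_1)+\dots+\omega_m(k_m)}$ for all
$k\in\Z^m$;
\item[(b)] $\sigma(T_j)=\T$ for each $j$, and every point of $\T^m$ is
a joint approximate eigenvalue of $T$;
\item[(c)] each of the operators $T_j$, $T_j^{-1}$ and $T_j+T_j^{-1}$
is transitive.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Phi$ be the set of the functions $z_j$, $z_j^{-1}$ and
$(z_j+z_j^{-1})/2$, $1\le j\le m$. Each of them maps $\T^m$ onto $\T$
or $[-1,1]$, and is injective on the spectrum of a simple model.

We construct simple models $t_{(N)}$ on spaces
$K_0\subset K_1\subset\cdots$, and constants
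$\kappa_1,\kappa_2,\dots$, such that for $1\le n\le N$, the model
$t_{(N)}$ links the set of all pairs of unit vectors in $K_{n-1}$ with
constant $\kappa_n$. We start with $K_0=\C$ and
$t_{(0)}=(1,\dots,1)$.

Suppose that $t_{(N)}$ has been constructed, and choose linking sets
$\L_{n,N}$, $1\le n\le N$. For $q\in\L_{n,N}$ and $\phi\in\Phi$,
Lemma~\ref{interp} gives a polynomial $p$ in one variable such that
$q_\phi=p\circ\phi$ satisfies
\begin{equation}\label{onevar}
\|q_\phi\|_\infty<1,\qquad q_\phi(t_{(N)})=q(t_{(N)}).
\end{equation}
Choose also an integer $l_N>N$ with
\begin{equation}\label{radius}
1+\sup_k\|t_{(N)}^k\|\le\Big(1+\frac1{N+1}\Big)^{l_N}.
\end{equation}
Let $\F_N$ consist of all these $q_\phi$, the monomials $z^k$ with
$\max|k_j|\le l_N$, and the elements of $\F_{N-1}$ (where $\F_{-1}$ is
empty). Proposition~\ref{step}, with $\F=\F_N$ and
$\epsilon=2^{-N-1}$, yields $K_{N+1}$, $t_{(N+1)}$ and $\kappa_{N+1}$.

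Let $H$ be the completion of $\bigcup K_N$, and let $\Pi_N$ be the
orthogonal projection onto $K_N$. For fixed $k$, the operators
$t_{(N)}^k\Pi_N$ have norm at most $e^{\omega(k)}$, and by
Proposition~\ref{step}\,(a) they converge on $\bigcup K_N$. Hence they
converge strongly on $H$. Multiplication is strongly continuous on
bounded sets, so the limits are the powers $T^k$ of a commuting tuple
$T$ of invertible operators, and (a) holds. Summing the errors in
Proposition~\ref{step}\,(a), we get for $q\in\F_N$ and $v\in K_N$,
\begin{equation}\label{limit}
\begin{gathered}
\|q(T)v-q(t_{(N)})v\|\le2^{-N}\|v\|,\\
\|q(T)\|\le\max(\|q(t_{(N)})\|,\|q\|_\infty)+2^{-N}.
\end{gathered}
\end{equation}

By \eqref{limit} with $q=z_j^{\pm l_N}$ and \eqref{radius}, the
spectral radii of $T_j$ and $T_j^{-1}$ are at most $1$. Thus
$\sigma(T_j)\subset\T$. If $v$ is a unit eigenvector of $t_{(N)}$ with
joint eigenvalue $\lambda$, then $\|T_jv-\lambda_jv\|\le2^{-N}$. Since
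$\sigma(t_{(N)})$ is $2^{-N}$-dense in $\T^m$ for $N\ge1$, (b)
follows.

To prove (c), let $\phi\in\Phi$ and let $\xi,\zeta\in H$ be unit
vectors. Fix $n$ and unit vectors $a,b\in K_{n-1}$ with
$\|\xi-a\|,\|\zeta-b\|\le1/4$. For $N\ge n$ put $v=\Pi_N\xi$ and
$w=\Pi_N\zeta$. Then $\|v-a\|^2+\|w-b\|^2\le1/8$, so by \eqref{link}
there is $q\in\L_{n,N}$ with
$$
\Re\langle q(t_{(N)})v,w\rangle>1/8,\qquad\|q(t_{(N)})\|<\kappa_n .
$$
From \eqref{onevar} and \eqref{limit} we get
$\|q_\phi(T)\|\le\kappa_n+1$ and
$$
\Re\langle q_\phi(T)\xi,\zeta\rangle\ge\frac18-2^{-N}
-(\kappa_n+1)\big(\|\xi-\Pi_N\xi\|+\|\zeta-\Pi_N\zeta\|\big).
$$
Here $n$ is fixed, so the right hand side is positive for large $N$.
Thus there is a polynomial $p$ with
$\langle p(\phi(T))\xi,\zeta\rangle\ne0$. If $\phi(T)$ had a
non-trivial closed invariant subspace, this would fail for $\xi$ in
the subspace and $\zeta$ orthogonal to it.
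\end{proof}

\section{Operators with real spectra}\label{realsp}

\begin{thm}\label{real}
Let $M_1,\dots,M_m$ be non-increasing real-valued functions on
$]0,\infty[$ with $\inf M_j>1$. Consider commuting tuples
$P=(P_1,\dots,P_m)$ of bounded operators on a complex Hilbert space,
such that each $\sigma(P_j)$ is real and has more than one point, and
\begin{equation}\label{resj}
\|(z-P_j)^{-1}\|\le\frac{M_j(|\Im z|)}{|\Im z|},\qquad
z\in\C\setminus\R,\quad1\le j\le m .
\end{equation}
Every such tuple has a non-trivial closed common invariant subspace if
and only if at least one $M_j$ satisfies Levinson's condition
\eqref{lev}.

If no $M_j$ satisfies \eqref{lev}, then for each $\epsilon>0$ there is
such a tuple on $\ell^2$, with Taylor spectrum $[-1,1]^m$, for which
every $P_j$ is transitive and $\|P_j-P_j^*\|\le\epsilon$.
\end{thm}

\begin{proof}
The sufficiency is the theorem of Lyubich and Matsaev, and we recall
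how it reduces to Wermer's theorem. Suppose that $M=M_j$ satisfies
\eqref{lev}. Put $T=e^{i\alpha P_j}$, where $0<\alpha\le1$ is so small
that $\sigma(T)$ has more than one point. Cauchy's formula on a
rectangle of height $2y\le2$ gives
$\|T^k\|\le Ce^{|k|y}M(y)/y$. Let $x_k$ be the measure of
$\{y\in\,]0,1];\ \log M(y)\ge|k|^{1/2}\}$. Taking $y=x_k+|k|^{-1/2}$
for large $|k|$, we get $\log\|T^k\|\le C(|k|x_k+|k|^{1/2})$. Since
$$
\sum_{k\ge1}\frac{x_k}k\le\int_0^1\big(1+2\log^+\log M(y)\big)dy<\infty,
$$
\eqref{wer} holds. Wermer's theorem gives a non-trivial closed
subspace that is invariant under all operators commuting with $T$, and
in particular under $P_1,\dots,P_m$.

Now suppose that no $M_j$ satisfies \eqref{lev}. We pass from
majorants to weights by the usual Legendre transform, cf.\
\cite[Chapter VII]{Ko}, and drop the index $j$ while doing so. Since
$M$ is unbounded, there is $y_0\in\,]0,1[$ with $M(y_0)\ge9$. Let
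$\tilde M=M/9$ on $]0,y_0]$ and $\tilde M=1$ on $]y_0,\infty[$. For a
small constant $0<c\le1/4$, put
\begin{equation}\label{leg}
\omega(k)=\inf_{y>0}\big(\log\tilde M(y)+cy|k|\big).
\end{equation}
This is a concave non-decreasing function of $|k|$ with
$0\le\omega(k)\le c|k|$, so it is subadditive. For $k\ge1$, let $y_k$
be the measure of $\{y;\ \log\tilde M(y)\ge k\}$; note that $y_k<1$.
If $y<y_k$, then $\log\tilde M(y)\ge k\ge cky_k$, and if $y\ge y_k$,
then $cyk\ge cky_k$. Hence $\omega(k)\ge cky_k$, and
$$
\sum_{k\ge1}\frac{\omega(k)}{k^2}\ge c\sum_{k\ge1}\frac{y_k}k
\ge c\int_0^{y_0}\log^+\log\tilde M(y)\,dy=\infty .
$$
In particular $\omega$ is unbounded, so it is a quasi-analytic weight.

Let $T$ be the tuple given by Theorem~\ref{circle} for the $m$ weights
so obtained, and put
$$
P_j=\tfrac12(T_j+T_j^{-1}).
$$
Each $P_j$ is transitive and has spectrum $[-1,1]$. The Taylor
spectrum \cite{Ta} of $P$ is contained in the product of these
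spectra, and it contains all joint approximate eigenvalues, so it is
$[-1,1]^m$.

We drop the index again. From $\|T^{\pm1}\|\le e^c$ and the polar
decomposition we get $\|T-(T^*)^{-1}\|\le2\sinh c$, and therefore
$$
\|P-P^*\|\le2\sinh c .
$$
This is at most $\epsilon$ when $c$ is small. If $y=|\Im z|>y_0$ and
$c$ is small enough, it also gives
$$
\|(z-P)^{-1}\|\le\frac1{y-\sinh c}\le\frac{\inf M}y .
$$
It remains to consider $0<y\le y_0$. Write $z=\cosh(s-i\theta)$ with
$s>0$. Then $y=\sinh s\,|\sin\theta|$ and
$|\sinh(s-i\theta)|^2=\sinh^2s+\sin^2\theta$. Consequently both $y$
and $y/|\sinh(s-i\theta)|$ are at most
$\min(\sinh s,1)\le\min(2s,1)$. The expansion of the Poisson kernel
gives
$$
(z-P)^{-1}=\frac1{\sinh(s-i\theta)}\sum_{k\in\Z}e^{-(s-i\theta)|k|}\,T^k ,
$$
and by \eqref{leg},
$\|T^k\|\le\tilde M(y)e^{cy|k|}\le\tilde M(y)e^{s|k|/2}$. Since
$\sum_ke^{-s|k|/2}\le1+4/s$, we conclude that
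$$
\|(z-P)^{-1}\|\le\frac{\min(2s,1)}y\Big(1+\frac4s\Big)\tilde M(y)
\le\frac{9\tilde M(y)}y=\frac{M(y)}y .
$$
Thus \eqref{resj} holds.
\end{proof}

\section{Some examples and a remark}\label{further}

\begin{ex}
Suppose that for small $y$,
$$
M(y)=\exp\exp\frac1{y\,(\log(1/y))^{\beta}} .
$$
If $\beta>1$, every operator with spectrum $[-1,1]$ that satisfies
\eqref{res} has a non-trivial invariant subspace. For $\beta=1$ there
is a transitive one on $\ell^2$.
\end{ex}

\begin{ex}
Since $M$ need not be regular, a transitive operator can have almost
the resolvent growth of a self-adjoint operator on a sequence of
lines. Let $\mu(y)\to\infty$ arbitrarily slowly as $y\to0$. Starting
from $y_1=1$ and $A_0=2$, choose $A_k\ge A_{k-1}$ with
$y_k\log\log A_k\ge2$, and then $y_{k+1}\le y_k/2$ with
$\mu(y_{k+1})\ge A_k$. Put $M=A_k$ on $[y_{k+1},y_k[$ and $M=2$ on
$[1,\infty[$. Then \eqref{lev} fails, and Theorem~\ref{real} gives a
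transitive $P$ with spectrum $[-1,1]$ such that
$$
\|(z-P)^{-1}\|\le\mu(y_k)/y_k,\qquad|\Im z|=y_k,\quad k\ge2 .
$$
\end{ex}

\begin{ex}
In Theorem~\ref{circle} it is enough that $\sum\omega(k)/k^2$ diverges
on one side. So there is a transitive $T$ with $\sigma(T)=\T$ whose
positive powers grow arbitrarily slowly, while
$\log\|T^{-k}\|=O(k/\log k)$ as $k\to+\infty$. The weight cannot
vanish on the positive side, since a contraction whose spectrum
contains $\T$ has a non-trivial invariant subspace \cite{BCP}.
\end{ex}

\begin{remark}\label{compact}
Matsaev \cite{Ma} proved that $P$ has a non-trivial invariant subspace
if $P-P^*$ is compact with singular values satisfying
$\sum s_n/n<\infty$. Whether compactness alone is enough is a
well-known open problem, see \cite{LS}. The doubling in
Proposition~\ref{step} repeats each finite model infinitely many
times, so our construction does not decide this question.
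\end{remark}

\end{document}
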